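# Durfee's inequality in every characteristic, via the compactified Jacobian

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Durfee's inequality $6p_g<\mu$ for every normal two-dimensional hypersurface singularity over an algebraically closed field of any characteristic. Here $\mu$ is the rank of the vanishing cohomology, with no Swan term added. We also prove it in mixed characteristic, for the singularities of an arithmetic surface whose closed fiber is reduced and locally planar. As a consequence, the Lie algebra of the generalized Jacobian of such a surface has colength at most one sixth of the order of the discriminant in that of the Néron model. The constant is optimal.

The main ingredient is a theorem about curves. On an integral curve with planar singularities, in any characteristic, every exterior power of the Lazarsfeld bundle has a theta divisor. We deduce it from the smooth complex case, due to Farkas, Mustață and Popa, by using Abel maps into the compactified Jacobian.

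## 1. Introduction

Let $X$ be a normal surface singularity defined by a single equation, $p_g$ its geometric genus, and $\mu$ its Milnor number. Over $\mathbf C$, Durfee [9] conjectured in 1978 that $6p_g\le\mu$. Our main result is the theorem of (2.1). It gives this inequality over an algebraically closed field of any characteristic, and for arithmetic surfaces with reduced, locally planar closed fiber.

Our starting point is the paper of Esteves, Gagné and Kleiman [11]. They studied the compactified Jacobian $\bar J$ of an integral curve through its Abel maps, over an arbitrary base. They proved autoduality for curves with double points, and asked about all planar singularities; Arinkin [3] answered them. We use the same Abel maps for a different purpose. A hypersurface singularity is a one-parameter family of planar curves, and we obtain Durfee's constant $6$ from a dimension count in $\bar J$.

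Over $\mathbf C$, the problem has a long history. Xu and Yau [21] treated quasi-homogeneous singularities. Kollár and Némethi [15] treated those whose link is an integral homology sphere, and they survey other cases. Enokizono [10] proved the conjecture when the exceptional curve has nonnegative Euler characteristic; in effect, he proved that $-K^2\le 6p_g$ on the minimal resolution. For recent work on the full complex conjecture and on its sharper and higher-dimensional forms, see [22] and the references there. We claim no priority for the inequalities over $\mathbf C$. The new cases are positive and mixed characteristic, where neither Hodge theory nor Kodaira vanishing on the ambient threefold is available.

Here is the theorem on curves that replaces those tools. Let $C$ be an integral Gorenstein curve of genus $g\ge2$, and let $Q$ be the dual of the kernel of $H^0(\omega_C)\otimes\mathcal O_C\to\omega_C$. Suppose first that $C$ is smooth, complex and not hyperelliptic. Farkas, Mustață and Popa [12] proved that, for $\xi$ of degree $g-1-2i$, the bundle $\wedge^iQ\otimes\xi$ has a section if and only if $\xi$ is a difference of effective divisors of degrees $g-1-i$ and $i$.

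Suppose next that $C$ has planar singularities, in any characteristic. The locus of differences still makes sense in $\bar J$, and it has dimension less than $g$ by a theorem of Altman, Iarrobino and Kleiman [1]. We conclude in Proposition (3.3) that $\wedge^iQ\otimes\xi$ has no cohomology for general $\xi$. In particular, the Minimal Resolution Conjecture holds for canonical curves with planar singularities.

To apply this result, we realize $X$ as the singularity of a family of curves of genus $2i+1$. We extend $\wedge^iQ\otimes\xi$ from the generic fiber in two ways, using the dualizing sheaf of the family and that of a modification. The first extension has no cohomology, and the second has nonpositive Euler characteristic. Comparing them gives $-K^2\le6p_g$. The argument is a local version of the slope arguments of Cornalba–Harris [6] and Moriwaki [18], and a higher-rank version of the line bundle estimate in [15].

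The inequality $-K^2\le 6p_g$ falls short of Durfee's when the exceptional curve has large genus. To close the gap, we adjoin $N$th roots of three parameters, apply the same comparison to a carefully chosen singular modification of the cover, and let $N$ grow. The modification must be left singular because Bertini's theorem fails on a resolution in characteristic $p$.

The method has limits. It fails for complete intersections, as does Durfee's inequality [13]; see Remark (3.7). In mixed characteristic, we do not treat nonreduced closed fibers. Finally, if $m$ is the multiplicity, we obtain the refinement $6p_g\le\mu+1-m$ when the tangent cone is reduced, but in general only $6p_g<\mu+1-m/2$.

Section 2 states the theorem and discusses $\mu$. Section 3 treats theta divisors and derives the basic inequality. Section 4 proves the theorem and applies it to Néron models.

## 2. Durfee's inequality

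**(2.1)** *Statement.* Let $\Lambda$ be a complete discrete valuation ring with uniformizer $t$ and algebraically closed residue field $k$. Call
$$X=\operatorname{Spec}\Lambda[[x,y]]/(f)$$
a *surficial germ* if $X$ is normal and the image of $f$ in $k[[x,y]]$ is a nonzero, squarefree nonunit. Let $\mathfrak m$ be its maximal ideal. Every normal singularity $\operatorname{Spec}k[[x,y,t]]/(f)$ becomes a surficial germ over $k[[t]]$ after a linear change of variables; see the proof of Lemma (2.2).

Assume $X$ is singular, and let $Y\to X$ be a resolution [17], with reduced exceptional curve $E=\sum E_j$. A generator of $\omega_X$ identifies $\omega_Y$ with $\mathcal O_Y(K)$, where $K$ is a divisor supported on $E$. Let $e$ denote the $\ell$-adic Euler characteristic, and set
$$p_g:=\operatorname{length}H^1(Y,\mathcal O_Y),\qquad \mu:=12p_g+K^2+e(E)-1 .$$
Neither number depends on $Y$. Over $\mathbf C$, the number $\mu$ is the Milnor number by Laufer's formula [16]. For its meaning in general, see Remark (2.3) and Corollary (4.5).

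Choose $Y$ so that $\mathfrak m\mathcal O_Y$ is invertible, say $\mathfrak m\mathcal O_Y=\mathcal O_Y(-M)$. Write
$$M=\sum m_jE_j,\qquad r_j:=-M\cdot E_j\ge0 .$$
Then the multiplicity of $X$ is $m=-M^2=\sum r_jm_j$.

**Theorem** (Durfee's inequality). *Let $X$ be a singular surficial germ.*

(1) *On the minimal resolution, $-K^2\le 6p_g$.*

(2) *We have*
$$6p_g\ \le\ \mu+1-\frac12\sum_j r_j\Bigl(m_j+\frac1{m_j}\Bigr).$$
*In particular, $6p_g<\mu+1-m/2\le\mu$. If the tangent cone is reduced, then $6p_g\le\mu+1-m$.*

The last assertion follows from the displayed one, because a reduced tangent cone forces $m_j=1$ whenever $r_j>0$.

**Lemma (2.2).** *In the setting of (2.1), there are $x_1,x_2$ with $\Lambda[[x,y]]=\Lambda[[x_1,x_2]]$ and with the following properties.*

(i) *The curves $x_1=0$, $x_2=0$ and $t=0$ on $X$ are reduced, and no two have a common component.*

(ii) *The effective divisors $H_\nu:=\operatorname{div}(x_\nu)-M$ on $Y$ are disjoint, contain no $E_j$, and avoid the singular points of $E$.*

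**Proof.** Take $x_\nu$ of the form $ax+by+ct$ with $a,b,c\in\Lambda$. Since $x,y,t$ generate $\mathcal O_Y(-M)$, every requirement except reducedness holds when the residues of the coefficients are general.

Suppose $\Lambda$ has characteristic $0$. Set $l:=ax+by$. Then $X$ is finite and generically étale over $\Lambda[[l]]$. So only finitely many of the curves $l+ct=0$ lie in the branch locus. Vary $c$ within its residue class to avoid them. Then the curve $l+ct=0$ on $X$ is generically reduced, hence reduced.

Otherwise, $\Lambda=k[[t]]$. As $k$ is perfect and $X$ is normal, the three partial derivatives of $f$ define a map from the punctured spectrum of $X$ to $\mathbf P^2$. The closure of its graph in $X\times\mathbf P^2$ has closed fiber of dimension at most $1$. Take $(a:b:c)\in\mathbf P^2(k)$ off this fiber. Then $df$ and $a\,dx+b\,dy+c\,dt$ are independent on the punctured spectrum, so the curve $ax+by+ct=0$ is reduced. This argument uses only the normality of $X$, so it also proves the claim made in (2.1). ∎

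**Remark (2.3).** Suppose $\Lambda=k[[t]]$. By finite determinacy [5] and Bertini's theorem, $X$ is the only singularity of some surface $S_0\subset\mathbf P^3$. Let $S$ be a smooth surface of the same degree, and $\tilde S$ a resolution of $S_0$. Then $\chi(\mathcal O_{\tilde S})=\chi(\mathcal O_S)-p_g$ and $K_{\tilde S}^2=K_S^2+K^2$. So Noether's formula yields
$$\mu=e(S)-e(S_0).$$
Thus $\mu$ is the rank of the vanishing cohomology of a smoothing.

If $\dim k[[x,y,t]]/(f_x,f_y,f_t)$ is finite, then by Deligne's formula [7] it is the sum of $\mu$ and a Swan conductor. So the theorem holds a fortiori for this Jacobian Milnor number.

**Remark (2.4).** Let $f$ be a form of degree $d$ in $x,y,t$ whose reduction defines a smooth plane curve. One blowup resolves $X$, and
$$-K^2=d(d-2)^2,\qquad 6p_g=d(d-1)(d-2),\qquad \mu=(d-1)^3 .$$
Thus, over every $\Lambda$, equality holds in (2) for every $d\ge2$, and the constant $6$ in (1) cannot be lowered.

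## 3. Theta divisors

**(3.1)** *The bundle $Q$.* Let $C$ be an integral projective Gorenstein curve of arithmetic genus $g\ge2$ over an algebraically closed field. Then $\omega_C$ is generated by its global sections. Define $Q$ by the exact sequence
$$0\to\omega_C^{-1}\to H^0(\omega_C)^\vee\otimes\mathcal O_C\to Q\to0 .$$
It is a vector bundle of rank $g-1$ and slope $2$, and it can be formed in families.

Fix $i$ with $0\le i\le g-1$, and let $P$ be the scheme of invertible sheaves of degree $g-1-2i$. For $\xi\in P$, we have $\chi(\wedge^iQ\otimes\xi)=0$. Set
$$\Theta:=\{\xi\in P\mid H^0(\wedge^iQ\otimes\xi)\ne0\}.$$
Let $T\subset P$ be the set of $\xi$ such that $\mathcal I_Z\cong\mathcal I_{Z'}\otimes\xi$ for some subschemes $Z,Z'$ of lengths $i$ and $g-1-i$.

In a family, $\Theta$ is locally the zero set of a determinant. Also, $T$ is closed. Indeed, the condition says that two Abel maps from $\operatorname{Hilb}^i\times\operatorname{Hilb}^{g-1-i}\times P$ to $\bar J^{-i}$ agree; moreover, $\bar J^{-i}$ is separated [2] and the Hilbert schemes are proper.

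We use two known results.

(Differences) *If $C$ is smooth and not hyperelliptic, and the characteristic is $0$, then $\Theta=T$.* See [12, Corollary in the Introduction].

(Dimension) *If $C$ has planar singularities, then $\dim\operatorname{Hilb}^i_C\le i$.* See [1].

**Lemma (3.2).** *If $C$ has planar singularities, then $T\ne P$.*

**Proof.** Set $d:=g-1-i$, and fix $Z$. If $\mathcal I_Z\cong\mathcal I_{Z'}\otimes\xi$, then $\mathcal I_Z$ embeds in $\xi$ with colength $d$. Since $C$ is Gorenstein, $\xi^{-1}$ embeds in $\mathcal I_Z^\vee$ with colength $d$.

At a point of $\operatorname{Quot}^d(\mathcal I_Z^\vee)$ with invertible kernel $\xi^{-1}$, the tangent space is $\operatorname{Hom}(\xi^{-1},\mathcal I_Z^\vee/\xi^{-1})$, which has dimension $d$. So, for each $Z$, the possible $\xi$ form a set of dimension at most $d$. Hence $\dim T\le i+d=g-1$, whereas $\dim P=g$. ∎

**Proposition (3.3)** (Theta divisors). *Let $C$ be an integral projective curve of genus $g\ge2$ with planar singularities, in any characteristic. For $0\le i\le g-1$ and for general $\xi$ of degree $g-1-2i$,*
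$$H^0(\wedge^iQ\otimes\xi)=H^1(\wedge^iQ\otimes\xi)=0 .$$

**Proof.** Call a curve *good* if $\Theta\ne P$. This condition is open in families.

Suppose $C$ is a flat double cover of $\mathbf P^1$, and let $A$ be the pullback of $\mathcal O(1)$. Then $Q\cong A^{\oplus(g-1)}$. A general invertible sheaf of degree $g-1$ has no cohomology, so $C$ is good. Similarly, $C$ is good if $g=2$, as then $Q$ is invertible. So assume $g\ge3$.

Let $\mathcal M$ be the stack over $\mathbf Z$ of geometrically integral curves of genus $g$ with planar singularities. It is smooth over $\mathbf Z$, and the smooth curves are dense in each fiber. Indeed, planar singularities are unobstructed and smoothable, and local deformations of a curve extend to global ones [8, §1]. A point of $\mathcal M$ of codimension at most $1$ is of one of three kinds.

(a) It is a smooth curve in characteristic $0$. Then it is hyperelliptic, or else (Differences) applies. In either case it is good.

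(b) It is a singular curve in characteristic $0$. The general singular fiber of a versal deformation of planar singularities has a single node. So the point is the generic point of the irreducible locus of integral one-nodal curves.

(c) It is the generic point of $\mathcal M_g\otimes\mathbf F_p$, which is irreducible [8].

The loci in (b) and (c) contain double covers of $\mathbf P^1$. So the point is good in every case.

Choose a connected scheme $B$, smooth over $\mathcal M$, whose image contains the given curve. Form $P$, $\Theta$ and $T$ over $B$. Then $P$ is regular, $P\to B$ is smooth with irreducible fibers, and $\Theta$ has pure codimension $1$. A component of $\Theta$ that does not dominate $B$ is the preimage of a prime divisor of $B$. There is no such component, since the points of $B$ of codimension $1$ are good.

So $\Theta$ is the closure of its generic fiber. That fiber lies in $T$ by (Differences), and $T$ is closed. Hence $\Theta\subset T$. Lemma (3.2) now implies that every curve in the family is good. ∎

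**Remark (3.4).** Suppose also that $\omega_C$ is very ample. By Serre duality and the criterion for integral curves in [12, §1], Proposition (3.3) says that the Minimal Resolution Conjecture holds for general sets of sufficiently many points on the canonical model of $C$.

**(3.5)** *Modifications.* Let $X$ be a surficial germ. By a *modification*, we mean an integral scheme $Y$ that is proper over $X$, is isomorphic to $X$ over the punctured spectrum, and has an ample Cartier divisor supported on the exceptional set. Thus $Y$ is the blowup of an ideal of finite colength. It need not be normal. Every resolution of the kind used in (2.1) is a modification.

If $Y$ is Gorenstein, define $K$ as in (2.1). For an effective exceptional Cartier divisor $D$, adjunction gives
$$\chi(\mathcal O_D(D))=\tfrac12D\cdot(D-K).\tag{3.5.1}$$
The global sections of $\omega_Y$ form an ideal $I$ of $\mathcal O_X$. By duality, its colength is at most the length of $H^1(Y,\mathcal O_Y)$.

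**Proposition (3.6).** *Let $Y$ be a Gorenstein modification of a surficial germ $X$, and set $h:=\operatorname{length}H^1(Y,\mathcal O_Y)$. Assume there are exceptional Cartier divisors $K_0$, $R$, $F$ such that*

(i) *$K=K_0+R$, where $K_0$ is nef, $R$ is effective, and $K_0\cdot R=0$, and*

(ii) *the global sections of $\omega_Y$ generate $\mathcal O_Y(K_0-F)$, where $F$ is effective.*

*Then $-K_0^2\le6h$.*

**Proof.** Set $Z:=F-K_0$. Then $I\mathcal O_Y=\mathcal O_Y(-Z)$; so $Z$ is effective and $-Z$ is nef. Fix $n$ with $\mathfrak m^n\subset\mathfrak mI$.

We begin by globalizing $X$. Pinch a smooth projective curve $\tilde C$ to get an integral curve $C$ that is smooth off one point $q$, and whose completion at $q$ is the closed fiber of $X$. Let $\nu$ be the multiplicity of $C$ at $q$. Taking for $\tilde C$ a suitable plane curve, we may assume that its gonality exceeds $n\nu+1$, and that $C$ has genus $g=2i+1$ with $i$ as large as we please.

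Local deformations of $C$ extend to global ones [8, §1], and formal deformations of a projective curve are algebraic. So there is a flat projective $\mathcal C/\Lambda$ with closed fiber $C$ and with completion $X$ at $q$. Let $\mathcal Y\to\mathcal C$ be the blowup that induces $Y$. Write $\omega$ for $\omega_{\mathcal C/\Lambda}$ and for its pullback to $\mathcal Y$. Set
$$V:=H^0(\mathcal C,\omega),\qquad V':=H^0(\mathcal C,I\omega),\qquad c:=\operatorname{length}(V/V')\le h .$$

We claim that $V'$ generates $I\omega$. Let $q'\in C-q$, and let $\mathcal J\subset\mathcal O_C$ be the product of $\mathfrak m^n$ and the ideal of $q'$. A map $\mathcal J\to\mathcal O_C$ is a rational function on $\tilde C$ with at most $n\nu+1$ poles, so is constant. By duality, $H^0(\omega_C)\to\omega_C/\mathcal J\omega_C$ is surjective. By Nakayama's lemma, so is $V\to\omega/\mathfrak m^n\omega\oplus\omega(q')$, where $\omega(q')$ is the fiber at $q'$. The claim follows. Hence $V'$ generates $\omega(-Z)$ on $\mathcal Y$.

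Next we form two bundles. Let $Q$ on $\mathcal C$ and $Q'$ on $\mathcal Y$ be the cokernels of
$$\omega^{-1}\to V^\vee\otimes\mathcal O_{\mathcal C}\quad\text{and}\quad\omega^{-1}(Z)\to V'^\vee\otimes\mathcal O_{\mathcal Y}.$$
By Proposition (3.3), there is an invertible sheaf $\xi$ of degree $0$ on $C$ such that $\wedge^iQ\otimes\xi$ has no cohomology on $C$. Lift $\xi$ to $\mathcal C$. Then $\wedge^iQ\otimes\xi$ has no cohomology on $\mathcal C$ either. Let $\mathcal E$ be its pullback to $\mathcal Y$, and set
$$\mathcal E':=\wedge^iQ'\otimes\xi(R).$$

Both bundles have rank $\rho:=\binom{2i}{i}$, and they agree on the generic fiber. So their cohomology groups have finite length, and we may form $\chi$ using lengths. The Leray spectral sequence gives $\chi(\mathcal E)=-\rho h$. On the other hand, $H^0(\mathcal E')$ is torsion free, so it vanishes, and $\chi(\mathcal E')\le0$. Thus
$$\chi(\mathcal E')-\chi(\mathcal E)\le\rho h.\tag{3.6.1}$$

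Finally, we compute the left side. Given bundles $\mathcal F,\mathcal F'$ on $\mathcal Y$ that are identified on the generic fiber, embed both in $\mathcal G:=t^{-N}\mathcal F$ with $N\gg0$, and set
$$[\mathcal F':\mathcal F]:=\chi(\mathcal G/\mathcal F)-\chi(\mathcal G/\mathcal F').$$
This index is transitive, and is additive on exact sequences that agree generically. Also, $[\mathcal E':\mathcal E]$ is the left side of (3.6.1).

The Koszul complexes resolve $\mathcal E$ and $\mathcal E'$. For $0\le j\le i$, their $j$th terms are
$$\wedge^{i-j}V^\vee\otimes\omega^{-j}\otimes\xi\quad\text{and}\quad\wedge^{i-j}V'^\vee\otimes\omega^{-j}\otimes\xi(R+jZ).$$
The first lattice has colength $\binom{2i}{i-j-1}c$ in the second. The sheaf $\omega^{-j}\otimes\xi$ has Euler characteristic $-2i(2j+1)$ on the fibers, and is trivial near the exceptional set. So, by (3.5.1), the index of the $j$th terms is
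$$\frac12\binom{2i+1}{i-j}(R+jZ)\cdot(jZ-K_0)-2i(2j+1)\binom{2i}{i-j-1}c .$$

We need three alternating sums:
$$\sum_j(-1)^jj\binom{2i+1}{i-j}=-\frac\rho2,\qquad \sum_j(-1)^jj^2\binom{2i+1}{i-j}=-\frac{\rho}{2(2i-1)},$$
$$\sum_j(-1)^j(2j+1)\binom{2i}{i-j-1}=\frac{\rho}{2(2i-1)} .$$
They are the coefficients of $z^i$ in $-z(1+z)^{2i-1}$, in $-z(1-z)(1+z)^{2i-2}$, and in $z(1-z)(1+z)^{2i-2}$. Since $R\cdot K_0=0$, we obtain
$$\frac1\rho[\mathcal E':\mathcal E]=\frac14Z\cdot(K_0-R)-\frac{Z^2}{4(2i-1)}-\frac{ic}{2i-1}.$$

Now $Z\cdot K_0=F\cdot K_0-K_0^2\ge-K_0^2$, as $K_0$ is nef. Also $Z\cdot R\le0$ and $Z^2\le0$, as $-Z$ is nef. So (3.6.1) yields
$$-K_0^2\le\Bigl(4+\frac{4i}{2i-1}\Bigr)h .$$
Let $i$ tend to infinity. ∎

**Remark (3.7).** Apart from Proposition (3.3), the proof works when the closed fiber of $X$ is any reduced complete intersection. Take for $X$ the cone over a smooth complex intersection of two quintics in $\mathbf P^3$. Then $-K^2=1225$ and $6p_g=1200$. Hence Proposition (3.3) fails for some integral curves whose only singularity is a complete intersection of embedding dimension $3$.

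## 4. Proof and application

**(4.1)** *Proof of Part (1), and notation.* Start with the minimal resolution, and blow up points until the ideal $I$ of (3.5) becomes invertible. Let $K_0$ be the pullback of the canonical divisor of the minimal resolution, and $R$ the relative canonical divisor. Then $K_0$ is nef, and $\mathcal O(K_0)$ has the same global sections as $\mathcal O(K_0+R)$. So Proposition (3.6) applies, and it gives Part (1).

For Part (2), take a resolution $Y$ on which $\mathfrak m$ is invertible and $E$ has simple normal crossings. Choose it with as few exceptional curves as possible. For real $s\ge0$, set
$$D_s:=\lfloor sM\rfloor,\qquad \ell(s):=\operatorname{length}H^1(Y,\mathcal O_Y(D_s)).$$
Since $X$ is normal, $H^0(\mathcal O_Y(D_s))=H^0(\mathcal O_Y)$. So (3.5.1) gives
$$\ell(s)=p_g+\tfrac12D_s\cdot(K-D_s).\tag{4.1.1}$$

The Kawamata–Viehweg theorem holds for birational morphisms of excellent surfaces [14, Theorem 10.4]. Since $-sM$ is nef, it gives
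$$H^1(Y,\omega_Y(-D_s))=0.\tag{4.1.2}$$
In particular, $H^1(\omega_Y)=0$. So $H^0(\mathcal O_D(D))=0$ by duality for each effective exceptional $D$. Hence
$$\ell(s)\ge p_g.\tag{4.1.3}$$

Write $\langle\ \rangle$ for the mean value of a function of $s=\alpha_1+\alpha_2+\alpha_3$ as $(\alpha_1,\alpha_2,\alpha_3)$ runs over the unit cube. Finally, set
$$L:=K+E-3M .$$

**Lemma (4.2).** *For every nef exceptional $\mathbf Q$-divisor $P$ on $Y$,*
$$P^2-2L\cdot P\le6\langle\ell\rangle .$$

**Proof.** Take $x_1,x_2$ as in Lemma (2.2), and $N\ge2$ invertible in $k$. Adjoin roots $u_1^N=x_1$ and $u_2^N=x_2$ to get a cover $X_2$ of $X$. Then adjoin $u_3^N=t$ to get $X_3$. On the punctured spectrum, the three branch curves are reduced and disjoint. So $X_2$ is a surficial germ over $\Lambda$, and $X_3$ is one over $\Lambda[u_3]$. We shall construct a modification of $X_3$ to which Proposition (3.6) applies.

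Let $\varphi\colon W_0\to Y$ be the normalization of $Y$ in $X_2$. As $H_1$ and $H_2$ are disjoint, $(u_1,u_2)$ is an invertible ideal on $W_0$, say $\mathcal O(-M')$, and $NM'=\varphi^*M$. Fix $a_3\ge0$, and write $s=(a_1+a_2+a_3)/N$. Decomposing into eigensheaves and then dualizing, we get
$$\begin{aligned}
\varphi_*\mathcal O(a_3M')&=\bigoplus_{0\le a_1,a_2<N}\mathcal O_Y(D_s)\,u_1^{a_1}u_2^{a_2},\\
\varphi_*\omega_{W_0}(-a_3M')&=\bigoplus_{0\le a_1,a_2<N}\omega_Y(-D_s)\,u_1^{-a_1}u_2^{-a_2}.
\end{aligned}\tag{4.2.1}$$

The singular points of $W_0$ lie over the nodes of $E$ and over $E\cap(H_1\cup H_2)$. Those of the first kind are tame quotient singularities, so rational. Resolve them, and call the result $W$. Leave those of the second kind alone.

Consider a point of the second kind, say over $q\in E_j\cap H_1$. On the henselization at $q$, write $x_2=(\text{unit})v^{m_j}$ and $x_1=x_2z$, where $v$ and $z$ are equations of $E_j$ and $H_1$. Set $N_j:=N/\gcd(N,m_j)$. The local ring of $W$ is obtained by adjoining first $v^{1/N_j}$, which gives a regular ring in which $z$ is squarefree, and then $w:=z^{1/N}$. So $W$ is Gorenstein. Set
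$$\mathcal L:=\omega_W(-(N-1)M').$$
If $\eta$ generates $\omega_Y$ at $q$, then $\mathcal L$ is generated at our point by
$$\eta\,v^{-1+1/N_j}\,w^{1-N}u_2^{N-1}.\tag{4.2.2}$$

We claim that some global section generates $\mathcal L$ there. Take $a_1=a_3=N-1$, and choose $a_2$ so that $m_js$ has fractional part $1-1/N_j$. Then $s\ge1$. There is an exact sequence
$$0\to\omega_Y(-D_{s-1})\xrightarrow{\ x_1\ }\omega_Y(-D_s)\to\omega_Y(-D_s)|H_1\to0,$$
and $H_1$ is affine. So, by (4.1.2), a global section $\sigma$ generates $\omega_Y(-D_s)$ at $q$. By (4.2.1) and the rationality of the resolved points, $\sigma u_1^{-a_1}u_2^{-a_2}$ is a global section of $\mathcal L$. It is a unit times (4.2.2), as claimed. Thus the base locus of $\mathcal L$ lies in the regular locus of $W$.

Suppose $\mathcal L$ has negative degree on an exceptional curve $\Gamma$. Then $\Gamma$ lies in the base locus. As $-M'$ is nef, $\Gamma$ is a $(-1)$-curve and $M'\cdot\Gamma=0$. Contracting $\Gamma$ changes neither the sections of $\mathcal L$ nor the singular points. Repeating, we reach a surface $W_{\min}$ on which the corresponding sheaf $\mathcal L_0$ is nef.

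In the other direction, blow up regular points of $W$ to get a surface $W'$ on which the base ideal of $\mathcal L$ is invertible. Then
$$\mathcal L':=\omega_{W'}(-(N-1)M')=\mathcal L_0(R),$$
where $R$ is effective and exceptional over $W_{\min}$. The sections of $\mathcal L'$ generate $\mathcal L_0(-F)$ with $F$ effective.

Since $t$ is a section of $\mathcal O(-NM')$, we can form the flat cyclic cover
$$\psi\colon Y':=\operatorname{Spec}\bigoplus_{a=0}^{N-1}\mathcal O_{W'}(aM')\,u_3^a\to W' .$$
It is a Gorenstein modification of $X_3$, possibly not normal, and $\omega_{Y'}=\psi^*\mathcal L'$.

The sections of $\omega_{Y'}$ are sums of products $\sigma u_3^a$ with $\sigma\in H^0(\mathcal L'(aM'))$. Now $\sigma u_1^a$ and $\sigma u_2^a$ are sections of $\mathcal L'$, and locally $u_3$ is a multiple of $u_1$ or $u_2$. So the sections of $\omega_{Y'}$ generate exactly $\psi^*\mathcal L_0(-F)$.

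Therefore Proposition (3.6) applies to $Y'$. By (4.2.1), it gives
$$-N\mathcal L_0^2\le6\sum_{0\le a_1,a_2,a_3<N}\ell\Bigl(\frac{a_1+a_2+a_3}N\Bigr).\tag{4.2.3}$$
Here $\mathcal L_0^2$ makes sense because $X_2$ is Gorenstein, so that $\mathcal L_0$ is the sheaf of an exceptional divisor.

Let $P'$ be the pullback of $P$ to $W'$. We have $(\mathcal L_0-P')^2\le0$ and $R\cdot P'\ge0$. Hence
$$-\mathcal L_0^2\ge P'^2-2\mathcal L'\cdot P'=N^2(P^2-2L_N\cdot P),$$
where, by the Hurwitz formula and the relations $H_\nu\sim-M$,
$$L_N:=K+\sum_j\Bigl(1-\frac1{N_j}\Bigr)E_j-3\Bigl(1-\frac1N\Bigr)M .$$
Combine this bound with (4.2.3), divide by $N^3$, and let $N$ tend to infinity. Then $L_N$ tends to $L$, and the Riemann sums of the step function $\ell$ tend to $\langle\ell\rangle$. ∎

The next lemma is the usual Zariski decomposition of a log canonical divisor; compare [20]. Set
$$G:=\sum\frac{\gcd(m_j,m_{j'})^2}{m_jm_{j'}},$$
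where the sum has one term for each node of $E$, and $E_j,E_{j'}$ are the components through it.

**Lemma (4.3).** *There is an exceptional $\mathbf Q$-divisor $B$ such that $L-B$ is nef and $-B^2\le G$.*

**Proof.** Let $g_j$ be the genus of $E_j$, and $v_j$ the number of nodes on it. Then
$$L\cdot E_j=2g_j-2+v_j+3r_j .$$
Call a chain $E_1,\dots,E_n$ a *twig* if $g_j=r_j=0$ for all its members, if $v_1=1$ and $v_j=2$ for $j>1$, and if it is maximal with these properties. Since $E$ is connected and some $r_j$ is positive, the twigs are disjoint, and $E_n$ meets a further component $E_{n+1}$ lying in no twig.

On a twig, $b_j:=-E_j^2\ge2$ by the choice of $Y$. Also $m_{j+1}=b_jm_j-m_{j-1}$, with $m_0:=0$. So the numbers $q_j:=m_j/m_1$ are increasing integers, and consecutive ones are coprime. Set
$$\beta_j:=q_j\sum_{l=j}^n\frac1{q_lq_{l+1}},\qquad B_{\rm tw}:=\sum_{j=1}^n\beta_jE_j .$$
Then $\beta_jq_{j+1}-\beta_{j+1}q_j=1$ for $1\le j\le n$, where $\beta_{n+1}:=0$. It follows that
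$$B_{\rm tw}\cdot E_1=-1,\qquad B_{\rm tw}\cdot E_j=0\ \ (1<j\le n),\qquad B_{\rm tw}\cdot E_{n+1}=1/q_{n+1}\le\tfrac12 .$$
Hence $-B_{\rm tw}^2=\beta_1$, which is the contribution to $G$ of the nodes on the twig.

Let $B$ be the sum of the $B_{\rm tw}$. Then $-B^2\le G$, and $L-B$ has degree $0$ on each curve in a twig. If $E_j$ lies in no twig and meets $\tau$ of them, then
$$(L-B)\cdot E_j\ge2g_j-2+3r_j+(v_j-\tau)+\tau/2 .$$
The right side is nonnegative if $g_j>0$ or $r_j>0$. Otherwise, $v_j-\tau\ge1$ by connectedness. Moreover, if $v_j-\tau=1$, then $\tau\ge2$, as $E_j$ lies in no twig. So $L-B$ is nef. ∎

**(4.4)** *Proof of Part (2).* Apply Lemma (4.2) with $P:=L-B$. It gives $B^2-L^2\le6\langle\ell\rangle$. So, by Lemma (4.3),
$$6\langle\ell\rangle\le12\langle\ell\rangle+L^2+G.\tag{4.4.1}$$
We evaluate the right side exactly, and bound the left side from below. Set $r:=\sum r_j=-M\cdot E$.

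Note that $\langle s\rangle=3/2$ and $\langle s^2\rangle=5/2$. The fractional part $\{s\}$ is uniformly distributed, and is independent of each $\alpha_\nu$. So, for a function $\phi$ of period $1$,
$$\langle\phi\rangle=\int_0^1\phi,\qquad\langle s\phi\rangle=\frac32\int_0^1\phi .$$
Recall also the classical integral
$$\int_0^1\{as\}\{bs\}\,ds=\frac14+\frac{\gcd(a,b)^2}{12ab}.$$

Since $D_s=sM-\sum\{m_js\}E_j$, these formulas yield
$$\langle D_s\rangle=\tfrac32M-\tfrac12E,\qquad
\langle D_s^2\rangle=-\tfrac52m+\tfrac32r+\tfrac14E^2+\tfrac1{12}\sum E_j^2+\tfrac16G .$$
So (4.1.1) gives
$$12\langle\ell\rangle+G=12p_g+9M\cdot K-3E\cdot K+15m-9r-\tfrac32E^2-\tfrac12\sum E_j^2 .$$
Furthermore,
$$L^2=K^2+E^2+2E\cdot K-6M\cdot K-9m+6r,$$
and adjunction gives $e(E)=-E\cdot K-\frac12E^2-\frac12\sum E_j^2$. Adding, we find
$$12\langle\ell\rangle+L^2+G=\mu+1+3M\cdot K+6m-3r.\tag{4.4.2}$$

For the lower bound, write $s=n+\sigma$ with $n:=\lfloor s\rfloor$. Then $D_s=nM+D_\sigma$. So (4.1.1) gives
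$$\ell(s)=\ell(\sigma)+\tfrac12nM\cdot K+\tfrac12n^2m+n\sum r_j\lfloor m_j\sigma\rfloor .$$
The integer $n$ takes the values $0,1,2$ with probabilities $\frac16,\frac23,\frac16$. So $\langle n\rangle=1$ and $\langle n^2\rangle=4/3$. Moreover,
$$6\langle n\lfloor m_j\sigma\rfloor\rangle=6\int_0^1\bigl(\tfrac32-\sigma\bigr)\lfloor m_j\sigma\rfloor\,d\sigma=\frac{5m_j}2-3+\frac1{2m_j}.$$
Therefore, by (4.1.3),
$$6\langle\ell\rangle\ge6p_g+3M\cdot K+\frac{13}2m-3r+\sum\frac{r_j}{2m_j}.\tag{4.4.3}$$

Together, (4.4.1), (4.4.2) and (4.4.3) give
$$6p_g\le\mu+1-\frac m2-\sum\frac{r_j}{2m_j}.$$
Since $m=\sum r_jm_j$, the theorem is proved. ∎

To state the application, let $\mathcal C/\Lambda$ be a flat projective Gorenstein family of curves whose generic fiber is smooth, geometrically connected, and of genus $g\ge2$. Set $\lambda_n:=\det R\Gamma(\mathcal C,\omega^n)$. Mumford's isomorphism trivializes $\lambda_1^{13}\otimes\lambda_2^{-1}$ at the generic point. The order $d(\mathcal C)$ of this trivialization is the order of the *discriminant*. Let $\operatorname{Sw}$ be the Swan conductor of the first cohomology group of the generic fiber, and define the *conductor* to be
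$$a(\mathcal C):=e(\mathcal C_k)-(2-2g)+\operatorname{Sw}.$$

**Corollary (4.5).** *Assume that $\mathcal C_k$ is reduced with planar singularities. Let $\mathcal Y$ be the minimal resolution of $\mathcal C$, and $\mathcal N$ the Néron model of the generic Jacobian. Then $d(\mathcal C)=a(\mathcal C)+\sum\mu$, where the sum runs over the singular points of $\mathcal C$, and*
$$6\operatorname{length}\bigl(\operatorname{Lie}\mathcal N/\operatorname{Lie}\operatorname{Pic}^0_{\mathcal C/\Lambda}\bigr)\le d(\mathcal C)-\max\{a(\mathcal C),a(\mathcal Y)\}.$$

**Proof.** The completion of $\mathcal C$ at each singular point is a surficial germ. Set $p:=\sum p_g$. As $\mathcal Y_k$ has a reduced component, $\operatorname{Pic}^0_{\mathcal Y/\Lambda}$ is the identity component of $\mathcal N$ by Raynaud's theorem [4, 9.5/4]. So the length in question is the colength of $H^1(\mathcal O_{\mathcal C})$ in $H^1(\mathcal O_{\mathcal Y})$, namely $p$.

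By Riemann–Roch, the index of $\lambda_n(\mathcal Y)$ over $\lambda_n(\mathcal C)$ is $-p+\binom n2\sum K^2$. Hence
$$d(\mathcal C)=d(\mathcal Y)+\sum(12p_g+K^2).$$
Saito's theorem [19] says that $d(\mathcal Y)=a(\mathcal Y)$, as $\mathcal Y$ is regular. So Part (1) of the theorem gives $6p\le d(\mathcal C)-a(\mathcal Y)$.

Finally, $a(\mathcal Y)=a(\mathcal C)+\sum(e(E)-1)$. So $d(\mathcal C)=a(\mathcal C)+\sum\mu$, and Part (2) gives $6p\le d(\mathcal C)-a(\mathcal C)$. ∎
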